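\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\oS}{\overline{\mathcal S}}
\newcommand{\oZ}{\overline Z}
\newcommand{\PH}{\PP\overline{\Omega\mathcal M}_{g,n}}
\newcommand{\bb}{\mathbf b}
\newcommand{\Div}{\operatorname{Div}^0}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
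\newcommand{\vol}{\operatorname{vol}}

\title{Masur-Veech volumes and the cycle classes of torus covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift the intersection formula for Masur-Veech volumes of Chen, M\"oller, Sauvaget and Zagier from numbers to cycles. In every component of every stratum of Abelian differentials, the loci of degree~$d$ torus covers with prescribed linear relations among the branch points equidistribute without loss of mass at the boundary. Their normalized homology classes converge to an explicit tautological class. The volume formula is the degree of the one-dimensional case.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Masur-Veech volume of a stratum of Abelian differentials has two very different descriptions. It is the growth rate of the number of torus covers (\cite{EO}), and by the main theorem of Chen, M\"oller, Sauvaget and Zagier (\cite{CMSZ}) it is an intersection number. Both descriptions compute degrees of algebraic cycles. We prove that the homology classes of the cycles themselves agree asymptotically, for families of torus covers of any dimension.

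Let $g,n\geq 1$ and let $\mu=(m_1,\ldots,m_n)$ consist of non-negative integers with sum $2g-2$. We write $\cS=\PP\Omega\cM_{g,n}(\mu)$ for the projectivized stratum and $\oS$ for its closure in the projectivized Hodge bundle $p\colon\PH\to\oM_{g,n}$. With $\xi=c_1(\cO(1))$, the formula of \cite[Theorem~1.1]{CMSZ} reads
\begin{equation}\label{eq:CMSZ}
\vol(\Omega\cM_{g,n}(\mu))=\frac{2(2\pi i)^{2g}}{(2g-3+n)!}\int_{\oS}\beta_i\,\xi\,,
\qquad \beta_i=\frac{\xi^{2g-2}}{m_i+1}\prod_{j\neq i}\psi_j\,.
\end{equation}

Let $\Div\cong\ZZ^{n-1}$ be the group of divisors $D=\sum w_iz_i$ of degree zero supported on the marked points, and let $W\subset\Div$ be any subgroup, say of rank~$k$. Consider the moduli stack $H_d(\mu,W)$ of degree~$d$ maps $f\colon (X,z_1,\ldots,z_n)\to E$ between smooth connected curves, with $E$ of genus one, such that
$$\operatorname{div}(f^*\omega_E)=\sum m_iz_i\qquad\text{and}\qquad f_*D\sim0\quad\text{for all $D\in W$}.$$
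Its push-forward under $f\mapsto f^*\omega_E$ is a cycle $Z_d(\mu,W)$ of dimension $n-k$ in~$\cS$, with closure $\oZ_d(\mu,W)$ in $\oS$. For $W=\Div$ this is the union of the Teichm\"uller curves generated by surfaces tiled with $d$ squares. For $W=0$ it is the whole Hurwitz space of torus covers.

For $D=\sum w_iz_i$ and $D'=\sum w'_iz_i$ in $\Div$ we put $w_J=\sum_{i\in J}w_i$ and
\begin{equation}\label{eq:theta}
\theta(D,D')=\sum_{i=1}^n w_iw_i'\,\psi_i-\sum w_Jw'_J\,\delta_{g',J}\ \in H^2(\oM_{g,n})\,,
\end{equation}
where each separating boundary divisor $\delta_{g',J}$ occurs once. Finally we let
$$\Delta_W=\det\bigl(\theta(D_i,D_j)\bigr)_{i,j=1}^k\qquad\text{and}\qquad c_g=\frac{g}{6B_{2g}}\,,$$
where $D_1,\ldots,D_k$ is a basis of~$W$ and $B_{2g}$ is the Bernoulli number. As usual $\sigma_r(d)=\sum_{a\mid d}a^r$.

\begin{Thm}\label{thm:main}
For every $\mu$ and every subgroup $W\subset \Div$ of rank $k$,
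\begin{equation}\label{eq:main}
\lim_{d\to\infty}\frac{[\oZ_d(\mu,W)]}{d^k\,\sigma_{2g-1}(d)}
=c_g\,\frac{(2g-1)!}{(2g-1+k)!}\;\xi^{2g-2}\,\Delta_W\cap[\oS]
\end{equation}
in $H_{2(n-k)}(\PH,\RR)$. The same holds for each connected component of the stratum.
\end{Thm}

No average over~$d$ is taken. The two sides may be paired with arbitrary cohomology classes, tautological or not, and the individual cycles on the left are in general not tautological (\cite{vZ}). The two extreme choices of~$W$ give the following statements.

\begin{Cor}\label{cor:curves}
The Teichm\"uller curves of square-tiled surfaces satisfy
$$\lim_{d\to\infty}\frac{[\oZ_d(\mu,\Div)]}{d^{n-1}\sigma_{2g-1}(d)}=c_g\,\frac{(2g-1)!}{(2g-3+n)!}\;\beta_i\cap[\oS]$$
for each~$i$, on each component of the stratum. Pairing this identity with $\xi$ gives~\eqref{eq:CMSZ}.
\end{Cor}

\begin{Cor}\label{cor:hurwitz}
The Hurwitz cycles satisfy $[\oZ_d(\mu,0)]/\sigma_{2g-1}(d)\to c_g\,\xi^{2g-2}\cap[\oS]$. In particular, for $g\geq2$ the space of simply branched admissible torus covers of degree~$d$, with labeled ramification points, has class
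$$(2g-2)!\,\frac{g}{6|B_{2g}|}\,\sigma_{2g-1}(d)\,\lambda_{g-1}+o(d^{2g-1})\quad\text{in } H^{2g-2}(\oM_g,\RR)\,.$$
\end{Cor}

For $g=2$ and $g=3$ the coefficient of $\sigma_{2g-1}(d)$ is $20\lambda_1=2\delta_0+4\delta_1$ and $504\lambda_2=252\lambda_1^2$ respectively. This agrees with the exact formulas of Lian (\cite{Lian}).

Formula~\eqref{eq:CMSZ} was preceded by the case of minimal strata in \cite{Sau18} and by the study of Hurwitz spaces in \cite{CMZ}. The Chern-Weil theory needed for the components was supplied in \cite{CoMZ24}. Later extensions concern quadratic differentials with odd zeros (\cite{CMS}, \cite{MP}) and Siegel-Veech constants of orbit closures without relative periods (\cite{CGM}). These volume and Siegel-Veech formulas are identities between numbers.

On the side of cycles, the closest results besides \cite{Lian} are the following. Oberdieck and Pixton (\cite{OP}) proved quasimodularity for the virtual classes of stable maps to a fixed elliptic curve. Iribar L\'opez (\cite{IL}) found the coefficient $|c_g|\sigma_{2g-1}(d)$ in the tautological projection of the $d$-elliptic locus in~$\mathcal A_g$, and modularity in the cohomology of the open space $\mathcal A_g$ is studied in \cite{GGI} and \cite{Yao}. Tayou and Tholozan (\cite{TT}) proved equidistribution of Hodge loci against compactly supported test forms. Such test forms do not determine the class of a closure, since mass could escape to the boundary. We show that in our situation it does not.

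\begin{Thm}\label{thm:equi}
There is a closed form $\Upsilon_W$ on $\cS$, defined in~\eqref{eq:UpsW}, such that
$$\lim_{d\to\infty}\frac1{d^k\sigma_{2g-1}(d)}\int_{Z_d(\mu,W)}\phi=\int_\cS\Upsilon_W\wedge\phi$$
for every continuous $2(n-k)$-form $\phi$ on the compact space $\PH$. The same holds on each component of~$\cS$.
\end{Thm}

The form $\Upsilon_W$ is the Masur-Veech measure transverse to a foliation of~$\cS$. For $W=\Div$ it is, up to scale, the form $\beta$ of Kontsevich (\cite{Kon}). The proof has two parts. We compute the class of $\Upsilon_W$ by comparing it with the curvature of the height pairing. We then exclude loss of mass by a recursion over the backbone graphs of \cite{CMSZ}, followed by positivity arguments. Formula~\eqref{eq:CMSZ} is not used, so we also obtain a new proof of it.

\subsection*{Further directions}
Our argument gives no rate of convergence in~\eqref{eq:main}. We also do not treat other orbit closures defined over~$\mathbb Q$. For those, one would need a substitute for the recursion in Proposition~\ref{prop:rec}.

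\subsection*{Organization of the paper}
Section~\ref{sec:measure} constructs $\Upsilon_W$ and proves a lower bound by counting lattice points. Section~\ref{sec:boundary} contains the intersection calculations at the boundary. The class of $\Upsilon_W$ is determined in Section~\ref{sec:class}. Section~\ref{sec:mass} proves the matching upper bound and deduces the results above. All moduli spaces are treated as stacks, and cohomology has real coefficients.

\section{Torus covers and the transverse measure}\label{sec:measure}

In this section we exhibit the cycles $Z_d(\mu,W)$ as the rational leaves of a foliation. The passage from lattice points to an invariant form is in the spirit of~\cite{TT}.

\subsection{Absolute periods}
Let $H=H_\ZZ\otimes\RR$ be the standard symplectic space of dimension $2g$. The Hermitian form $h(a+ib)=\langle a,b\rangle$ on $H_\CC$ has signature $(g,g)$. On $\cD=\{h>0\}\subset\PP(H_\CC)$ we let
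$$\Theta=dd^c\log h\,,\qquad \eta=-\Theta\qquad\bigl(dd^c=\tfrac{i}{2\pi}\partial\bar\partial\bigr),$$
so that $\Theta$ is the curvature form of $\cO(1)$. It has signature $(g-1,g)$.

Sending $[a+ib]$ to the plane $\Pi=\RR a+\RR b$ maps $\cD$ onto the manifold $\Gr$ of symplectic planes in~$H$. The fibers are upper half planes. On them $\eta$ is the invariant area form that gives mass $1/12$ to the modular fundamental domain. Hence there is a unique $\Sp(H)$-invariant form $\Upsilon$ of top degree on $\Gr$ whose pullback to $\cD$ satisfies
\begin{equation}\label{eq:Ups}
\Upsilon\wedge\Theta=c_g\,\Theta^{2g-1}\,.
\end{equation}

To explain the constant, give the quadric $\cQ=\{h=1\}\subset H_\CC$ the measure $d{\vol}/dh$, where $H_\ZZ+iH_\ZZ$ has covolume one. In coordinates with $h=\sum\pm|t_j|^2$ this lattice has Euclidean covolume $2^{-2g}$. The usual computation for the round sphere therefore shows that the image of this measure on $\cD$ is
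\begin{equation}\label{eq:leray}
\frac{(2\pi i)^{2g}}{(2g-1)!}\,\Theta^{2g-1}=24\,\zeta(2g)\,\Upsilon\wedge\eta\,.
\end{equation}
The map $\cQ\to\Gr$ is a principal $\SL_2(\RR)$-bundle. Since $-1\in\SL_2(\ZZ)$, equation~\eqref{eq:leray} says that the measure on $\cQ/\SL_2(\ZZ)$ has image $\zeta(2g)\Upsilon$ on $\Gr$.

Locally on $\cS$ we identify $H^1(X,\RR)$ with $H$. The period map to $\cD$ then pulls back $\Theta$, $\eta$ and $\Upsilon$ to globally defined forms, for which we keep the same letters.

\subsection{Relative periods}
For $D\in\Div$ choose a chain with boundary~$D$. Let $\bb_D\in H_1(X,\RR)=H^\vee$ be the class that has the same integrals as this chain against all holomorphic one-forms. It is a lift of the Abel-Jacobi image of~$D$. Its flat derivative $d\bb_D$ does not depend on the chain. If $(x_r,y_r)_{r=1}^g$ and $(x'_r,y'_r)_{r=1}^g$ are the coordinates of $\bb_D$ and $\bb_{D'}$ in a symplectic basis, the \emph{Betti form} is
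$$\vartheta(D,D')=\sum_{r=1}^g\,(dx_r\wedge dy'_r+dx'_r\wedge dy_r)\,.$$
We abbreviate $\bb_j=\bb_{D_j}$ and $\vartheta_{ij}=\vartheta(D_i,D_j)$. At a point with periods $a+ib$ we set
\begin{equation}\label{eq:UpsW}
\nu_j=\frac{a(d\bb_j)\wedge b(d\bb_j)}{\langle a,b\rangle}\,,\qquad \Upsilon_W=\Upsilon\wedge\nu_1\wedge\cdots\wedge\nu_k\,.
\end{equation}
The Abel-Jacobi map is holomorphic, so $d\bb_D$ is complex linear for the complex structure of the Jacobian. Thus $\frac12\vartheta(D,D)$ is the semipositive $(1,1)$-form given by the squared Hodge norm of $d\bb_D$. The splitting $H=\Pi\oplus\Pi^\perp$ is orthogonal for the Hodge norm, and $\nu_j$ is the contribution of~$\Pi$. Therefore
\begin{equation}\label{eq:nu}
0\leq\nu_j\leq\tfrac12\vartheta_{jj}\,.
\end{equation}

Let $\cT$ be the vector bundle over $\Gr$ with fiber $(\Pi^\vee)^k$. The restriction $\bb_j|_\Pi$ records the period of the differential along the chain bounding $D_j$. Period coordinates show that the local maps $(\Pi,\bb_1|_\Pi,\ldots,\bb_k|_\Pi)\colon\cS\to\cT$ are submersions whose fibers are projective linear of complex dimension $n-k$. They define a foliation $\cF_W$ of~$\cS$, and $\Upsilon_W$ is the pullback of a volume form on~$\cT$.

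Each leaf is a union of Teichm\"uller discs. On a leaf, $\eta$ is semipositive of rank one. Its kernel consists of the directions that fix the projectivized absolute periods.

\subsection{The lower bound}
Put $N_d=d^k\sigma_{2g-1}(d)$.

\begin{Prop}\label{prop:fatou}
If $\phi$ is a continuous $2(n-k)$-form on $\cS$ that is non-negative on the leaves of $\cF_W$, then
$$\liminf_{d\to\infty}\frac1{N_d}\int_{Z_d(\mu,W)}\phi\ \geq\ \int_\cS\Upsilon_W\wedge\phi\,.$$
\end{Prop}

\begin{proof}
By monotone convergence and a partition of unity we may assume that $\phi$ has compact support in a foliated chart. Integration along the plaques gives a continuous function $\Phi\geq 0$ with compact support on~$\cT$.

A degree $d$ torus cover inducing $(X,[\omega])$ is the same as an $\SL_2(\ZZ)$-orbit of pairs $(a,b)\in H_\ZZ^2$ that span~$\Pi$ and satisfy $\langle a,b\rangle=d$. The condition $f_*D_j\sim0$ means that $a(\bb_j)$ and $b(\bb_j)$ are integers. So the integral over $Z_d(\mu,W)$ is the sum of $\Phi$ over these orbits and over the resulting lattice in $(\Pi^\vee)^k$, which has covolume $d^{-k}$. As long as $(a,b)/\sqrt d$ stays in a compact subset of~$\cQ$, the lattice sum divided by $d^k$ converges uniformly to the fiber integral of~$\Phi$.

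For a continuous function $\rho$ with compact support on $\cQ$, the circle method for quadratic forms in at least four variables (\cite[Theorem~4]{HB}) gives
$$\frac1{\sigma_{2g-1}(d)}\sum_{\langle a,b\rangle=d}\rho\Bigl(\frac{(a,b)}{\sqrt d}\Bigr)\longrightarrow\frac1{\zeta(2g)}\int_\cQ\rho\,.$$
Indeed the singular series is
$$\sum_{q\geq 1}q^{-2g}\sum_{r\in(\ZZ/q)^\times}e^{2\pi ird/q}=\frac{\sigma_{1-2g}(d)}{\zeta(2g)}\,.$$
Inserting a weight $\rho\geq0$ whose $\SL_2(\ZZ)$-translates sum to at most one can only decrease our sum. Letting the sum of the translates increase to one and using~\eqref{eq:leray} proves the claim.
\end{proof}

We call a form $\phi$ as in the proposition \emph{sharp} for $W$ if $N_d^{-1}\int_{Z_d(\mu,W)}\phi$ converges to $\int_\cS\Upsilon_W\wedge\phi$ and this limit is finite.

\begin{Lemma}\label{lem:dom}
If $\phi$ is sharp and $\phi'$ is a continuous real form with $|\phi'|\leq C\phi$ on the leaves, then $N_d^{-1}\int_{Z_d(\mu,W)}\phi'\to\int_\cS\Upsilon_W\wedge\phi'$.
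\end{Lemma}

\begin{proof}
Apply Proposition~\ref{prop:fatou} to $C\phi+\phi'$ and to $C\phi-\phi'$.
\end{proof}

\section{Recursions via intersection theory}\label{sec:boundary}

In this section we show that the Hurwitz cycles with fixed target and their expected limits obey almost the same recursion. We also relate $\Delta_W$ to the classes~$\beta_i$. The analysis of the boundary follows \cite[Sections~3 and~9]{CMSZ}, with the ample class $\kappa_1$ in place of a $\psi$-class.

\subsection{Boundary divisors}\label{ssec:bd}
Let $\Xi\to\oS$ be the projectivized space of multi-scale differentials (\cite{BCGGM}). It is a smooth proper stack with normal crossing boundary, and its coarse space is projective (\cite{CCM}). The boundary consists of the horizontal divisor, whose local branches correspond to the horizontal nodes, and of divisors $\Xi_\Gamma$ indexed by graphs $\Gamma$ with two levels and no horizontal edges. An edge $e$ carries a twist $p_e\geq1$. The differential vanishes on the lower level to order $\ell_\Gamma=\operatorname{lcm}(p_e)$ along $\Xi_\Gamma$. We call $\Gamma$ \emph{deficient} if the genera of its upper vertices have sum less than~$g$.

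\begin{Lemma}\label{lem:van}
We have $\xi^{2g}=0$. The class $\xi^{2g-1}$ vanishes on every family of stable curves with a non-separating node. The class $\xi^{2g-2}$ vanishes on $\Xi_\Gamma$ if $\Gamma$ is deficient.
\end{Lemma}

\begin{proof}
Suppose that $\cO(-1)$ is a subbundle of a sum $\mathbb E'$ of Hodge bundles of total rank~$g'$. Then $c_{g'}(\mathbb E'(1))=0$. Multiplying by $c_{g'}(\mathbb E'^\vee(1))$ and using Mumford's relation $c(\mathbb E')c(\mathbb E'^\vee)=1$ gives $\xi^{2g'}=0$. This proves the first and the last claim. Over $\oM_{g-1,n+2}$ the Hodge bundle is an extension of a trivial line bundle by the Hodge bundle in genus $g-1$, and the same argument gives $\xi\cdot\xi^{2g-2}=0$.
\end{proof}

A graph that is not deficient is a tree whose lower vertices have genus zero. The differential on such a vertex has no residues, so it is the derivative of a rational function. If the vertex carries the set of legs $J$, it therefore moves in a Hurwitz space of dimension $|J|-2$. A \emph{backbone graph} is a non-deficient graph with only one lower vertex.

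\begin{Prop}\label{prop:beta}
On $\Xi$ the class $\beta_i$ is independent of~$i$, and for $W=\Div$ we have $\xi^{2g-2}\Delta_W=(2g-2+n)\,\beta_i$.
\end{Prop}

\begin{proof}
The leading coefficient of the differential at $z_i$ gives the relation $\xi+(m_i+1)\psi_i=\sum\ell_\Gamma[\Xi_\Gamma]$, summed over the graphs with $z_i$ on the lower level (\cite{Sau19}, \cite{CoMZ22}). So $(m_i+1)\psi_i-(m_j+1)\psi_j$ is a combination of divisors on which exactly one of $z_i,z_j$ is on the lower level. Multiply by $\xi^{2g-2}\prod_{l\neq i,j}\psi_l$. The deficient graphs drop out. For the other graphs, the vertex carrying that leg receives $|J|-1$ of the $\psi$-classes, which exceeds its dimension. Hence $\beta_i=\beta_j$.

By~\eqref{eq:theta} the quadratic form $\theta$ is a sum of squares of the linear forms $w_i$ and~$w_{J'}$, with coefficients $\psi_i$ and $-\delta_{g',J'}$. The Cauchy-Binet formula expands $\Delta_W$ as a sum over the sets of $n-1$ of these forms that are linearly independent on $\Div$. The terms without a boundary class add up to $\sum_i\prod_{j\neq i}\psi_j$. They contribute $\sum_i(m_i+1)\beta_i=(2g-2+n)\beta_i$.

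Consider a term with a factor $\delta_{g',J'}$. After multiplication by $\xi^{2g-2}$ we may replace this factor by a combination of non-deficient divisors $\Xi_\Gamma$ lying over it. Let $J$ be the set of legs of a lower vertex of such a $\Gamma$. The form $w_{J'}$ vanishes on the degree zero divisors supported on~$J$. By linear independence, at least $|J|-1$ of the other forms in the term do not. Their coefficients are $\psi$-classes of legs in $J$ or boundary divisors that separate~$J$. On $\Xi_\Gamma$ these classes are pulled back from the chosen vertex, so the term vanishes.
\end{proof}

\subsection{Covers of a fixed torus}
The Jacobian of the target defines a map $H_d(\mu,W)\to\cM_{1,1}$. Let $F_d(\mu,W)\in H_{2(n-k-1)}(\oM_{g,n})$ be the class of the closure of a general fiber. On the compactification by admissible covers, $\cO(-1)$ is the pullback of the Hodge bundle of $\oM_{1,1}$, which has degree $1/24$. Consequently
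\begin{equation}\label{eq:fixed}
p_*\bigl(\xi\cap[\oZ_d(\mu,W)]\bigr)=-\tfrac1{24}F_d(\mu,W)\,,\qquad\xi^2\cap[\oZ_d(\mu,W)]=0\,.
\end{equation}
Similarly, on $H_d(\mu,W)$ the form $\eta$ is the pullback of a form of mass $1/24$ on $\cM_{1,1}$. For a smooth closed form $\gamma$ on $\oM_{g,n}$ this gives
\begin{equation}\label{eq:fixedform}
\int_{Z_d(\mu,W)}\eta\wedge\gamma=\frac1{24}\int_{F_d(\mu,W)}\gamma\,.
\end{equation}
We compare $F_d(\mu,0)$ with $s(\mu)=p_*(\xi^{2g-1}\cap[\oS])$.

Let $\mathrm{ABB}$ be the finite set of twisted two-level graphs of type $\mu$ with a single lower vertex that carries at least two legs. It contains the set $\mathrm{BB}$ of backbone graphs. For $\Gamma\in\mathrm{ABB}$ we use the following notation.
\begin{itemize}
\item The lower vertex has genus $g_0$ and valence $n_0$, the gluing map is $\zeta_\Gamma$, and $m_\Gamma=(2g_0-2+n_0)\prod_ep_e/|\operatorname{Aut}\Gamma|$.
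\item $B_\Gamma$ is the class in $\oM_{g_0,n_0}$ of the Hurwitz space of covers of $\PP^1$ with poles of order $p_e$ at the nodes and ramification index $m_i+1$ at the legs.
\item For an upper vertex $v$, the signature $\mu_v$ lists the $m_i$ at its legs and the $p_e-1$ at its edges. The group $W_v$ is generated by the differences of its nodes.
\end{itemize}

\begin{Prop}\label{prop:rec}
With $\kappa_1=\pi_*(c_1(\omega_{\log})^2)$ on $\oM_{g,n}$ we have
\begin{align}
\kappa_1\cap F_d(\mu,0)&=\sum_{\Gamma\in\mathrm{ABB}}m_\Gamma\,\zeta_{\Gamma*}\Bigl(B_\Gamma\times\!\sum_{\sum d_v=d}\ \prod_vF_{d_v}(\mu_v,W_v)\Bigr),\label{eq:recF}\\
\kappa_1\cap s(\mu)&=\sum_{\Gamma\in\mathrm{BB}}m_\Gamma\,\zeta_{\Gamma*}\Bigl(B_\Gamma\times\prod_vs(\mu_v)\Bigr).\label{eq:recs}
\end{align}
\end{Prop}

\begin{proof}
On the family of stable curves over a normal base, view the differential as a section of $\omega_{\log}\otimes\cO(1)$. Its divisor is $\sum(m_i+1)z_i$ plus the lower level components over the boundary divisors. The bundle $\omega_{\log}$ is trivial along the sections~$z_i$. Hence $\kappa_1+(2g-2+n)\xi$ is the sum of the boundary divisors, each weighted by the vanishing order of the differential times the degree of $\omega_{\log}$ on the lower level.

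Apply this first to $\Xi$ and multiply by $\xi^{2g-1}$. Lemma~\ref{lem:van} removes the $\xi$-term and the deficient graphs. A non-deficient divisor with several lower vertices is contracted in $\oS$, since the relative scales of these vertices are free and are forgotten.

For a backbone graph there are $\prod p_e/\ell_\Gamma$ classes of prong-matchings. So $\ell_\Gamma[\Xi_\Gamma]$ maps to $\prod p_e/|\operatorname{Aut}\Gamma|$ times the product of $B_\Gamma$ with the projectivized product of the upper strata (see also \cite{Sau19}). Segre classes of cones are multiplicative, so on this product $\xi^{2g-1}$ pushes forward to
$$\sum_{\sum j_v=2g}\ \prod_v p_*\bigl(\xi^{j_v-1}\cap[\oS_v]\bigr)\,,$$
where $\oS_v$ is the compactified stratum of type $\mu_v$. By Lemma~\ref{lem:van} only the term with all $j_v=2g_v$ survives. This proves~\eqref{eq:recs}.

Now apply the same formula to the normalized space of admissible covers of a fixed curve~$E$, where $\xi=0$. The boundary lies over the divisors on which the branch points indexed by some $J$, with $|J|\geq2$, move to a rational tail of the target. The differential vanishes over the tail to the same order as the smoothing parameter of the node of the target. By the local equations of admissible covers, the pullback of this target divisor is the sum of the gluing maps with multiplicities $\prod p_e/|\operatorname{Aut}\Gamma|$. Components over the tail that carry no marked point have degree one, and we discard them together with the labels of their nodes.

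Suppose that more than one component remains over the tail. We can compose their maps to $\PP^1$ with independent affine transformations without changing the source curve. So the divisor is contracted in $\oM_{g,n}$, unless $|J|=2$. In that case both components are cyclic covers and disappear under stabilization, so that the weight is zero. What is left are the graphs in $\mathrm{ABB}$. Their upper components are independent covers of $E$, each of which sends all its nodes to one point. This is~\eqref{eq:recF}.
\end{proof}

\section{The class of the transverse measure}\label{sec:class}

The goal of this section is the following result. It holds on each component of $\Xi$ separately, since $\gamma$ may be supported on one of them.

\begin{Thm}\label{thm:class}
For every smooth closed $2(n-k)$-form $\gamma$ on $\Xi$,
$$\int_\cS\Upsilon_W\wedge\gamma=c_g\,\frac{(2g-1)!}{(2g-1+k)!}\int_\Xi\xi^{2g-2}\,\Delta_W\,[\gamma]\,,$$
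and the integral on the left converges absolutely.
\end{Thm}

\subsection{Invariant forms}
The forms $\Theta$, $\vartheta_{ij}$ and $\Upsilon_W$ are pulled back from $\cD\times(H^\vee)^k$. There they are invariant under $G=\Sp(H)\ltimes(H^\vee)^k$.

\begin{Lemma}\label{lem:inv}
There is a $G$-invariant form $\alpha$ such that
$$\Upsilon_W=c_g\,\frac{(2g-1)!}{(2g-1+k)!}\;\Theta^{2g-2}\wedge\det(\vartheta_{ij})+d\alpha\,.$$
\end{Lemma}

\begin{proof}
Let $V$ be the space of constant $2k$-forms on $(H^\vee)^k$. We regard $\Upsilon_W$ as a closed $\Sp(H)$-invariant form on $\cD$ with values in~$V$. The complex of invariant $V$-valued forms is a relative Lie algebra complex. After complexification it agrees with the corresponding complex on the compact dual $\Sp(g)/(\mathrm U(1)\times\Sp(g-1))=\PP^{2g-1}$. Its cohomology is therefore $\RR[\Theta]/(\Theta^{2g})\otimes V^{\Sp(H)}$.

It follows that $\Upsilon_W$ is cohomologous to $\Upsilon\wedge\bar\nu$, where $\bar\nu$ is the invariant projection of $\nu=\nu_1\wedge\cdots\wedge\nu_k\in V$. It also follows that $\Upsilon$ is cohomologous to a multiple of $\Theta^{2g-2}$. By~\eqref{eq:Ups} the factor is $c_g$.

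By the first fundamental theorem for the symplectic group, $\bar\nu$ is a polynomial of degree~$k$ in the symmetric matrix $(\vartheta_{ij})$. Since $\nu$ is invariant under $\SL_k$, this polynomial can be chosen $\SL_k$-invariant. It is then a multiple of the determinant.

To find the factor, let $\tau\colon V\to\RR$ be the sum of the coefficients of all monomials $\bigwedge_jdx_{j,r_j}\wedge dy_{j,r_j}$. This functional is $\Sp(H)$-invariant, so $\tau(\bar\nu)=\tau(\nu)=1$. In the expansion of the determinant, a cycle $\vartheta_{i_1i_2}\cdots\vartheta_{i_li_1}$ contributes the factor $(-1)^{l-1}2g$ to~$\tau$. These signs cancel the sign of the permutation, and
$$\tau\bigl(\det(\vartheta_{ij})\bigr)=\sum_{\sigma\in S_k}(2g)^{\#\text{cycles of }\sigma}=\frac{(2g-1+k)!}{(2g-1)!}\,.$$
This proves the lemma.
\end{proof}

\subsection{Stokes' theorem on the open stratum}
Let $L=-\log\|s\|^2\geq3$, where $s$ is a section defining the boundary of $\Xi$ and the metric is smooth. A \emph{gauge} is a smooth semipositive $(1,1)$-form on $\cS$ that equals a smooth closed form on $\Xi$ plus $dd^cu$, for some function $u=O(L)$. Sums of gauges are gauges.

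A smooth form on $\cS$ is \emph{tame} if it is bounded with respect to some positive definite gauge. The tame forms constitute an algebra that contains the smooth forms on~$\Xi$. The cut-off argument in the next lemma goes back to Gaffney (\cite{Gaf}).

\begin{Lemma}\label{lem:stokes}
\begin{itemize}
\item[i)] Tame forms of top degree are integrable.
\item[ii)] If $\alpha$ and $d\alpha$ are tame, then $\int_\cS d\alpha=0$.
\item[iii)] If $v=O(\log L)$, if $dd^cv$ is tame and if $R$ is tame, closed and of pure type, then $\int_\cS dd^cv\wedge R=0$.
\item[iv)] If $dd^cv$ is tame and $v$ is bounded on the support of $\rho\in C^\infty(\Xi)$, then $dd^c(\rho^2v)$ is tame.
\end{itemize}
\end{Lemma}

\begin{proof}
For a gauge with potential $u$, the function $u-CL$ is bounded above when $C$ is large. Hence it extends to a quasi-plurisubharmonic function on $\Xi$, and the gauge extends to a closed positive current. Non-pluripolar products of such currents on a compact K\"ahler manifold have finite mass (\cite[Proposition~1.6]{BEGZ}). Applying this on a smooth projective generically finite cover of $\Xi$ gives~i).

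Adding a large K\"ahler form to $-dd^c\log L=L^{-2}dL\wedge d^cL-L^{-1}dd^cL$ produces a gauge. So $d\log L$ and $dd^c\log L$ are tame. Let $\chi_T=\chi(T^{-1}\log L)$, where $\chi$ equals one on $[0,1]$ and zero on $[2,\infty)$. Then $d\chi_T$ and $dd^c\chi_T$ have norm $O(1/T)$. They are supported on $\{T\leq\log L\leq2T\}$, whose volume tends to zero by~i). Now ii) and iii) follow from
$$\int\chi_T\,d\alpha=-\int d\chi_T\wedge\alpha\,,\qquad\int\chi_T\,dd^cv\wedge R=\int v\,dd^c\chi_T\wedge R\,,$$
because the integrands on the right are bounded independently of~$T$.

For iv), the Cauchy-Schwarz inequality gives a gauge $\Omega$ with
$$\Omega+dd^c(\rho^2v^2)\geq\rho^2\,dv\wedge d^cv\,.$$
The left-hand side is then again a gauge. Thus $\rho\,dv$ is tame, and so is $dd^c(\rho^2v)$.
\end{proof}

By i) and ii), a closed tame form $R$ defines a closed current on $\Xi$ and hence a class $[R]\in H^*(\Xi)$. Classes can be tested against closed forms of pure type. So by iii), the class of a product of closed tame $(1,1)$-forms does not change if we add to one factor a tame form $dd^cv$ with $v=O(\log L)$.

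Let $\Lambda\geq0$ be the curvature form of the Hodge metric on the determinant of the Hodge bundle. The squared Hodge norm of a local generator of $\cO(-1)$, or of this determinant, lies between a positive constant and a power of~$L$. So $\Theta$ and $\Lambda$ differ from smooth representatives of $\xi$ and $\lambda_1$ by forms $dd^cv$ with $v=O(\log L)$. Moreover $\Theta+C\Lambda\geq0$ for large~$C$, since it comes from an invariant K\"ahler form on the projectivized Hodge bundle over the Siegel upper half space. Hence $\Theta$ is tame, and
\begin{equation}\label{eq:xi}
[\Theta^a\wedge R]=\xi^a\,[R]
\end{equation}
for every polynomial $R$ in closed tame $(1,1)$-forms. The case $R=1$ is the main theorem of \cite{CoMZ24} for Abelian differentials.

\subsection{The height pairing}
The Betti form is the curvature of the pullback of the Poincar\'e bundle, that is, of the archimedean height pairing. On the locus of compact type its class is $\theta(D,D')$ (\cite{Hain}). We use the following description of its singularities (\cite[Theorem~1.1]{BHJ} and \cite{HJ}). One has, bilinearly in $D$ and $D'$,
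$$\vartheta(D,D')=\theta_0(D,D')+dd^cu(D,D')\,,$$
where $\theta_0(D,D')$ is a smooth representative of~\eqref{eq:theta} on $\oM_{g,n}$ and $u(D,D')$ is smooth on the locus of compact type. Near any stable curve, contract the separating edges of the dual graph and give each other edge the length $-\log|t_e|$, where $t_e$ is its smoothing parameter. Then $u(D,D')$ equals, up to a bounded function, a constant times the energy pairing of the multidegrees of $D$ and $D'$ on this metric graph. We need only two consequences.
\begin{itemize}
\item[(H1)] $u(D,D')=O(1+|\log\|s_0\||)$, where $s_0$ defines the non-separating boundary divisor $\delta_0$.
\item[(H2)] For a stable curve $x$, let $K_x\subset\Div\otimes\RR$ consist of the divisors that have degree zero on each connected component of the normalization of $x$ at its non-separating nodes. If $D\in K_x$, then $u(D,D')$ is bounded near $x$ for all~$D'$.
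\end{itemize}
By (H1) each $\vartheta(D,D)$ is a gauge. By polarization all Betti forms are tame.

The energy pairing is not linear in the edge lengths, so a product of Betti forms need not represent the product of their classes. The next proposition identifies two situations where it does.

\begin{Prop}\label{prop:CW}
\begin{itemize}
\item[i)] For every polynomial $P$ in the Betti forms, $[\Theta^{2g-1}\wedge P(\vartheta)]=\xi^{2g-1}P(\theta)$.
\item[ii)] We have $[\Theta^{2g-2}\wedge\det(\vartheta_{ij})]=\xi^{2g-2}\Delta_W$.
\end{itemize}
\end{Prop}

\begin{proof}
A class on $\Xi$ that vanishes on the complement of a divisor is a sum of push-forwards from resolutions of the components of that divisor (\cite[Corollaire~8.2.8]{Del}). The class $[P(\vartheta)]-P(\theta)$ vanishes on the locus of compact type, where $u$ is smooth. So i) follows from~\eqref{eq:xi} and Lemma~\ref{lem:van}.

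For ii), the same reasoning reduces us to proving $[\det(\vartheta_{ij})]=\Delta_W$ on the complement $\Xi^\circ$ of the deficient divisors. Expand $\det(\theta_0+dd^cu)$ into products of minors. It suffices to show that for all $r\geq1$ and all divisors $A_i,A'_j$ the class of
$$R=\det\bigl(dd^cu(A_i,A'_j)\bigr)_{i,j=1}^r$$
vanishes on $\Xi^\circ$.

At a point of $\Xi^\circ$ every non-separating node is horizontal. Indeed, a vertical one would survive in some two-level undegeneration, which would then be deficient. So the open set $U\subset\Xi^\circ$ of curves with at most $r$ non-separating nodes has a complement of codimension greater than~$r$. Thus $H^{2r}(\Xi^\circ)$ injects into $H^{2r}(U)$. It remains to represent $[R]$, for any given compact set $Y\subset U$, by a closed tame form that vanishes near~$Y$.

For $x\in U$, the dual graph with its separating edges contracted is either a point or a connected graph with a cycle and at most $r$ edges. It has at most $r$ vertices, so $K_x$ has codimension at most $r-1$. Fix a metric on $U$. Choose $\varepsilon_x>0$ such that, on the ball of radius $2\varepsilon_x$ about $x$, property (H2) holds and $K_y\supset K_x$ at every point $y$. Cover $Y$ by finitely many of the balls of radius $\varepsilon_x$. If several of these balls meet, the space $K_x$ of the one with the largest radius is contained in those of the others.

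Choose smooth functions $\rho_x$ with compact support in these balls such that $\sum\rho_x^2=1$ near~$Y$. Choose linear projections $\pi_x$ onto $K_x$, and put
$$u'(D,D')=u(D,D')-\sum_x\rho_x^2\,u(\pi_xD,D')\,.$$
The subtracted function is bounded, and its $dd^c$ is tame by Lemma~\ref{lem:stokes}~iv). Hence $R'=\det(dd^cu'(A_i,A'_j))$ has the same class as~$R$. Near any point of~$Y$, the function $u'(D,\cdot)$ vanishes identically for all $D$ in a subspace of codimension at most $r-1$. The $r$ rows of the matrix defining $R'$ are therefore linearly dependent over $\RR$ there. So $R'=0$ near~$Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Consider the product of $(H^\vee)^k$ with the projectivized Hodge bundle over the Siegel upper half space. The group $G$ acts on it transitively and preserves the K\"ahler form $\Theta+C\Lambda+\sum_j\vartheta_{jj}$. Every $G$-invariant form has constant norm for this metric, and the metric pulls back to a gauge on $\cS$. So all forms in Lemma~\ref{lem:inv} descend to tame forms on~$\cS$. The theorem now follows from Lemma~\ref{lem:stokes}~ii) and Proposition~\ref{prop:CW}~ii).
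\end{proof}

\section{Conservation of mass}\label{sec:mass}

In this section we complete the proofs. The class $\kappa_1$ is ample on $\oM_{g,n}$ (\cite{Cor}). Fix a K\"ahler form $\kappa$ representing it, and put
$$\phi_W=\eta\wedge\kappa^{n-k-1}\,.$$
This form is positive on the leaves of $\cF_W$. We show first that its sharpness implies the two theorems, then that it suffices to treat $W=0$, and finally that $\phi_0$ is sharp.

\subsection{Reduction to a fixed target}

\begin{Lemma}\label{lem:red1}
If $\phi_W$ is sharp, then Theorems~\ref{thm:main} and~\ref{thm:equi} hold for $(\mu,W)$.
\end{Lemma}

\begin{proof}
The Teichm\"uller metric dominates a multiple of any smooth metric on $\oM_{g,n}$. Indeed, a local frame of the cotangent bundle of $\oM_{g,n}$ consists of quadratic differentials whose residue in the collar of a node is $O(t_e)$, and these have bounded $L^1$-norm (\cite{Mas}). Hence a vector tangent to a Teichm\"uller disc with $\eta$-norm one has bounded $\kappa$-norm. Such a vector spans the tangent space of a leaf together with the kernel of~$\eta$. Therefore
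$$\kappa^{n-k}\leq C\,\eta\wedge\kappa^{n-k-1}\quad\text{on the leaves of $\cF_W$.}$$

Lemma~\ref{lem:dom} now applies to all forms $\gamma$ and $\eta\wedge\gamma$ with $\gamma$ smooth on $\oM_{g,n}$. For closed $\gamma$ the limits are given by Theorem~\ref{thm:class}. In the second case we use in addition that $[\Theta\wedge\Upsilon_W]=\xi\,[\Upsilon_W]$, by Lemma~\ref{lem:inv} and~\eqref{eq:xi}. In view of~\eqref{eq:fixed} and~\eqref{eq:fixedform}, the two sides of~\eqref{eq:main} have the same pairing with all classes $p^*\gamma$ and $\xi\,p^*\gamma$. Both sides are annihilated by~$\xi^2$. The projective bundle formula proves~\eqref{eq:main}.

Let $\Omega$ be a K\"ahler form on $\PH$. By~\eqref{eq:main} and Theorem~\ref{thm:class}, the form $\Omega^{n-k}$ is sharp. On the leaves a multiple of it dominates any continuous form on $\PH$, even after multiplying that form by the indicator function of a component of~$\cS$. Lemma~\ref{lem:dom} gives Theorem~\ref{thm:equi}. Together with Theorem~\ref{thm:class} this yields~\eqref{eq:main} on each component.
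\end{proof}

\subsection{Reduction to the full Hurwitz space}

\begin{Lemma}\label{lem:red2}
If $\phi_0$ is sharp, then $\phi_W$ is sharp for every~$W$.
\end{Lemma}

\begin{proof}
Let $\Omega=M\kappa+\sum_j\vartheta_{jj}$ with $M\geq1$. By (H1), for large $C$ this form extends to a closed positive current on $\oM_{g,n}$ in the class
$$A=M\kappa_1+\sum_j\theta(D_j,D_j)+C\delta_0\,.$$
We choose $M$ so large that $A$ is ample. The non-pluripolar mass of a closed positive current in a nef class is at most the top self-intersection of the class (\cite[Proposition~1.20]{BEGZ}). We apply this on smooth projective models of the general fibers of $H_d(\mu,0)\to\cM_{1,1}$ and integrate over the base. The result is
$$\int_{Z_d(\mu,0)}\eta\wedge\Omega^{n-1}\leq-\int_{\oZ_d(\mu,0)}\xi\,A^{n-1}\,.$$
After division by $\sigma_{2g-1}(d)$, the right-hand side converges by Lemma~\ref{lem:red1} to
$$-c_g\int_{\oS}\xi^{2g-1}A^{n-1}=\int_\cS\Upsilon\wedge\eta\wedge\Omega^{n-1}\,.$$
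This equality uses $\xi^{2g-1}\delta_0=0$, Proposition~\ref{prop:CW}~i) and~\eqref{eq:Ups}. By Proposition~\ref{prop:fatou} the form $\eta\wedge\Omega^{n-1}$ is thus sharp for the zero subgroup. By~\eqref{eq:nu} it dominates $\nu_1\wedge\cdots\wedge\nu_k\wedge\phi_W$ on the leaves of $\cF_0$. Hence
\begin{equation}\label{eq:averaged}
\frac1{\sigma_{2g-1}(d)}\int_{Z_d(\mu,0)}\nu_1\wedge\cdots\wedge\nu_k\wedge\phi_W\longrightarrow\int_\cS\Upsilon_W\wedge\phi_W\,.
\end{equation}

Fix an elliptic curve $E$. On the fiber of $H_d(\mu,0)$ over $E$, the algebraic map $\mathrm{ev}=(f_*D_1,\ldots,f_*D_k)$ to $E^k$ is a submersion. Therefore the function
$$y\longmapsto\int_{\mathrm{ev}^{-1}(y)}\kappa^{n-k-1}$$
is lower semicontinuous on $E^k$. It is constant on a dense Zariski open set, where it is the degree of the fiber of a compactification of~$\mathrm{ev}$. So its value at the origin is at most its mean. The invariant volume form of mass one on $E^k$ pulls back to $d^k\nu_1\wedge\cdots\wedge\nu_k$. Integrating over $E$ we obtain
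$$\int_{Z_d(\mu,W)}\phi_W\ \leq\ d^k\int_{Z_d(\mu,0)}\nu_1\wedge\cdots\wedge\nu_k\wedge\phi_W\,.$$
Together with~\eqref{eq:averaged} and Proposition~\ref{prop:fatou} this proves the lemma.
\end{proof}

\subsection{The induction}
Let $e_g(d)=-24c_g\sigma_{2g-1}(d)$ be the $d$-th coefficient of the Eisenstein series $E_{2g}=1+\cdots$. We use the following standard fact. For $g\geq2$, a quasimodular form of mixed weight at most $2g$ has coefficients $a\,e_g(d)+o(d^{2g-1})$, where $a$ is the constant term of its part of weight $2g$. Indeed, after subtracting $aE_{2g}$ one is left with a cusp form, a derivative of a form of weight $2g-2$, and forms of lower weight. Applied to $\prod_v(E_{2g_v}-1)$ with $\sum g_v=g$, it gives
\begin{equation}\label{eq:conv}
\sum_{\sum d_v=d}\ \prod_ve_{g_v}(d_v)=e_g(d)+o(d^{2g-1})\,.
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:equi}]
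We argue by lexicographic induction on $(g,n)$. By Lemmas~\ref{lem:red1} and~\ref{lem:red2} it suffices to show that $\phi_0$ is sharp. For $g=1$ this is clear, since $Z_d(\mu,0)=\sigma_1(d)[\cS]$ and $\Upsilon=c_1=1$. Let $g\geq2$.

Suppose that $n=1$. Then $24\int_{Z_d(\mu,0)}\eta$ is the number of square-tiled surfaces with $d$ squares in the minimal stratum. We use two results of \cite{EO}. First, the generating series of these numbers is quasimodular of weight at most $2g$. So the numbers equal $a\,\sigma_{2g-1}(d)+o(d^{2g-1})$ for some constant~$a$. Second, their sum over $d\leq T$ is asymptotic to the Lebesgue volume of the surfaces of area at most~$T$. By~\eqref{eq:leray} this volume is $24\,\zeta(2g)\frac{T^{2g}}{2g}\int_\cS\Upsilon\wedge\eta$. Hence $a=24\int_\cS\Upsilon\wedge\eta$, which says that $\phi_0=\eta$ is sharp.

Suppose that $n\geq2$. Every upper vertex of a graph in $\mathrm{ABB}$ has smaller genus, or else has genus $g$ and fewer than $n$ marked points. The induction hypothesis and~\eqref{eq:fixed} therefore give
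$$F_d(\mu_v,0)=e_{g_v}(d)\bigl(s(\mu_v)+o(1)\bigr),\qquad F_d(\mu_v,W_v)=O\bigl(d^{2g_v-1+\operatorname{rk}W_v+\epsilon}\bigr).$$
Let $b$ be the first Betti number of $\Gamma$. Then $\sum_v\operatorname{rk}W_v=b$ and $\sum_vg_v=g-g_0-b$. So the term of $\Gamma$ in~\eqref{eq:recF} is $O(d^{2g-1-2g_0-b+\epsilon})$. It is negligible unless $g_0=b=0$, that is, unless $\Gamma$ is a backbone graph.

For a backbone graph all $W_v$ vanish and we apply~\eqref{eq:conv}. The errors $o(1)$ are harmless. The summands in~\eqref{eq:conv} all have the same sign, and those in which some $d_v$ is bounded contribute $o(d^{2g-1})$. Comparison with~\eqref{eq:recs} yields
$$\kappa_1\cap F_d(\mu,0)=e_g(d)\,\kappa_1\cap s(\mu)+o(d^{2g-1})\,.$$
We pair this with $\kappa_1^{n-2}$. By~\eqref{eq:fixedform}, \eqref{eq:xi} and~\eqref{eq:Ups},
$$\frac1{\sigma_{2g-1}(d)}\int_{Z_d(\mu,0)}\phi_0\longrightarrow-c_g\int_{\oS}\xi^{2g-1}\kappa_1^{n-1}=\int_\cS\Upsilon\wedge\phi_0\,.$$
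So $\phi_0$ is sharp.
\end{proof}

\subsection{Volumes and $d$-elliptic loci}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
The limit formula is Theorem~\ref{thm:main} for $k=n-1$, combined with Proposition~\ref{prop:beta}. By~\eqref{eq:fixed}, the number of square-tiled surfaces with $d$ squares is $-24\int_{\oZ_d(\mu,\Div)}\xi$. Put $r=2g+n-1$. In the normalization of \cite{CMSZ}, the sum of these numbers over $d\leq T$ is asymptotic to $\vol(\Omega\cM_{g,n}(\mu))\,T^r/2r$. On the other hand $\sum_{d\leq T}d^{n-1}\sigma_{2g-1}(d)\sim\zeta(2g)T^r/r$. Formula~\eqref{eq:CMSZ} now follows from $-24\,c_g\,\zeta(2g)\,(2g-1)!=(2\pi i)^{2g}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hurwitz}]
The first claim is the case $W=0$ of Theorem~\ref{thm:main}. For $\mu=(1,\ldots,1)$ the space $\oS$ maps with degree $(2g-2)!$ onto the projectivized Hodge bundle over $\oM_g$. There $\xi^{2g-2}$ pushes forward to $(-1)^{g-1}\lambda_{g-1}$, and $(-1)^{g-1}$ is the sign of $B_{2g}$.
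\end{proof}

\end{document}
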